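\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\euc}{\mathfrak e}
\newcommand{\e}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\sym}{\operatorname{sym}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[1]{\langle #1\rangle_\e}

\begin{document}

\title{Every motion of a closed surface is a limit of smooth isometric motions}
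\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every regular homotopy of a closed orientable surface in $\R^3$ can be approximated uniformly by a $C^\infty$ family of immersions, all inducing the same Riemannian metric. Isotopies are approximated by isotopies. Thus inextensibility alone places no restriction on the macroscopic motion of a smooth closed shell. For example, there is a smooth sphere that can be turned inside out without stretching. The main step is an exact solvability theorem for one-parameter families of convex caps, in which the common metric is one of the unknowns. It rests on the observation that, near a parabolic curve, a time-independent oscillation of the metric can be made to act at prescribed times.
\end{abstract}

{\bfseries Keywords}: Rigidity, Flexible surfaces, Isometric immersions, $h$-principle, Elastic shells

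{\footnotesize\tableofcontents}

\section{Introduction}

\paragraph{Background: rigidity of closed surfaces}
A surface in $\R^3$ is determined up to a rigid motion by its metric and its shape operator. Alpern, Kupferman and Maor \cite{AKM24} showed that this determination is stable: an immersion having small stretching and bending energies is close to one realizing both tensors exactly (see also \cite{CDM24,Bas26,LN26}). In a thin shell, however, bending is much cheaper than stretching. The first question about a shell is therefore which motions it can perform when only its metric is held fixed.

We call a smooth family of immersions $f_t:\M\to\R^3$ an \textbf{isometric motion} if the induced metric $f_t^*\euc$ does not depend on $t$. For closed $\M$, the following is known.
\begin{itemize}
\item \textbf{Rigidity}: Ovaloids are determined by their metrics \cite{CV27}. So are closed hypersurfaces of dimension at least three, unless their totally geodesic points disconnect them \cite{Sac62}.
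\item \textbf{Non-uniqueness}: A smooth metric may have uncountably many non-congruent smooth embeddings \cite{ST02}. Ghomi, Qiu, Raffaelli and Zhang \cite{GQRZ26} recently showed that these may even be tight. Neither construction yields a continuous deformation.
\item \textbf{Flexibility at low regularity}: There are flexible embedded polyhedra \cite{Con77}, although their enclosed volume cannot change \cite{Sab98}. In the class $C^1$, the Nash--Kuiper construction \cite{Nas54,Kui55} works with parameters \cite{Gro86}, and approximates any motion by an isometric one.
\end{itemize}
For smooth closed surfaces the classical expectation, going back to Euler, is that every isometric motion is rigid. This is recorded as an open problem in \cite{Sab23,GQRZ26}.

\paragraph{Main result: density of smooth isometric motions}
We determine which motions are uniform limits of smooth isometric ones. The answer is the same as in the class $C^1$: all of them. Throughout, $T=[0,1]$.

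\begin{theorem}\label{thm:main}
Let $\M$ be a closed orientable surface, let $u_t:\M\to\R^3$, $t\in T$, be a smooth family of immersions, and let $\delta>0$. Then there exist a smooth Riemannian metric $\g$ on $\M$ and a map $f\in C^\infty(T\times\M;\R^3)$ such that
\[
f_t^*\euc=\g\qquad\text{and}\qquad \max_\M|f_t-u_t|<\delta\qquad\text{for all }t\in T.
\]
If $u_t$ is an embedding for all $t$ in a closed set $T_0\subset T$, then $f_t$ can be chosen to be an embedding for all $t\in T_0$.
\end{theorem}

The metric cannot be prescribed, since ovaloids are rigid. The approximation cannot hold in $C^1$ unless $u_t$ is already isometric. Our construction gives no information on real-analytic surfaces.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] There is a smooth isometric motion of the sphere that starts and ends with embeddings, and exchanges the inner and the outer side.
\item[(b)] In every genus, the volumes enclosed by smooth embedded isometric motions are dense among the positive continuous functions on $T$.
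\end{enumerate}
\end{corollary}

For (a), apply Theorem~\ref{thm:main} to Smale's eversion \cite{Sma58}, with $T_0=\{0,1\}$. For (b), apply it to dilations of one embedding. In both cases we use that $f_t$ and $u_t$ have the same winding number about every point at distance more than $\delta$ from $u_t(\M)$.

\paragraph{Method: an exact filling theorem}
Finitely many Nash--Kuiper corrugations produce a smooth motion with small strain. The difficulty is to remove this strain, which depends on $t$, when the only free quantity is a metric, which does not.

We cover the surface with small spikes. Their bases are negatively curved, so the error can be carried up each spike by solving a hyperbolic equation. Each spike ends in a convex cap bounded by a parabolic circle. In the cap, a rapid oscillation of the metric forces a ripple whose amplitude is inversely proportional to the normal curvature along its crests. Near the parabolic circle this response peaks sharply at the times when the crests are aligned with the null direction of the second fundamental form. If that direction turns with $t$, then choosing the direction of the crests amounts to choosing a time. Using infinitely many layers of ripples, we show that all boundary data near those of a model motion can be filled exactly (Theorem~\ref{thm:fill}).

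For this to work, each cap must already be moving. The model motion comes from the limit of very slender surfaces, in which the isometry equation becomes linear.

Several ingredients are classical. We use Darboux's equation and his projective invariance of infinitesimal bendings (see \cite{HH06} for background), a partial Legendre transform, and Cohn-Vossen's separation of variables on surfaces of revolution \cite{CV29}. The model motion is a sliding bending in the sense of \cite{Sab23}. The iteration uses smoothing as in Nash \cite{Nas56}, and absorbs errors into the amplitude of an oscillation as in K\"all\'en \cite{Kal78}.

\paragraph{Structure of the paper}
Section~\ref{sec:slender} introduces the slender limit and states the filling theorem. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from it. The filling theorem is proved in Section~\ref{sec:fill}. Appendix~\ref{sec:NK} contains the version of the Nash--Kuiper construction that we need.

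\paragraph{Notations}
Smooth means $C^\infty$, jointly in all variables including $t$, and $\|\cdot\|_j$ is the $C^j$ norm in these variables. Differentials are taken at fixed $t$, and products of one-forms are symmetric products. We identify $\R^2$ with $\mathbb C$. Functions are extended across boundaries by Seeley's operator \cite{See64}, which is bounded on every $C^j$.

\section{Slender surfaces}\label{sec:slender}

\subsection{The isometry equation}

Let $z$ be a fixed function on a surface. To a map $F=(X,\zeta)$ into $\R^2\times\R$ and a number $\e>0$ we associate $f=(X,\e^{-1}z+\e\zeta)$. Then
\[
f^*\euc=\e^{-2}dz^2+Q_\e(F),\qquad Q_\e(F)=|dX|^2+2\,dz\,d\zeta+\e^2d\zeta^2 .
\]
A motion is therefore isometric exactly when $Q_\e(F_t)$ is independent of $t$. This condition makes sense also for $\e=0$. Let
\[
\Sigma=(X,z+\e^2\zeta),
\]
which for $\e>0$ is an affine image of $f$. For a variation $W=(W',w)$,
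\begin{equation}\label{eq:expand}
Q_\e(F+W)=Q_\e(F)+\cL W+\ip{dW,dW},\qquad \cL W=2\,d\Sigma\cdot dW,
\end{equation}
where $\ip{W,W}=|W'|^2+\e^2w^2$.

Suppose that $X$ is an immersion. The equation $Q_\e(F)=\g_0$ then implies that the metric $\g_0-2\,dz\,d\zeta-\e^2d\zeta^2$ is flat. This is \textbf{Darboux's equation} for $\zeta$. It is of second order, since the third derivatives cancel, and it depends smoothly on $\e$. Conversely, a solution for which this metric is positive determines $X$ locally, up to a plane isometry.

Using $X$ as coordinates and writing $\Sigma=(X,Z)$, the equation $\cL W=E$ reads $2\sym\nabla W'+2\,dZ\,dw=E$. Its compatibility condition is
\begin{equation}\label{eq:SV}
[Z,w]:=\operatorname{div}(\operatorname{cof}\nabla^2Z\,\nabla w)=-\tfrac12\operatorname{curl}\operatorname{curl}E .
\end{equation}
In particular, Darboux's equation is strictly hyperbolic where $\Sigma$ is negatively curved, and its characteristics are the asymptotic lines.

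We use the following standard fact \cite[Chapter~16]{Tay11}.
\begin{quote}
(H) Suppose that a second-order equation has a smooth solution on $[0,1]\times S^1$, at which it is strictly hyperbolic and the circles are non-characteristic. Then, for all nearby equations and nearby Cauchy data on $\{0\}\times S^1$, there is a unique nearby smooth solution on the whole cylinder. It depends continuously on the equation and the data in $C^\infty$, and smoothly on parameters. Changes in the data propagate no faster than the characteristics.
\end{quote}

\subsection{Linearity of the limit}

Consider a surface of revolution $(R(z)e^{i\theta},z)$, and set
\[
\g_0=|d(Re^{i\theta})|^2=R'^2dz^2+R^2d\theta^2,\qquad k=-R''/R .
\]
The \textbf{trivial solution} $F=(Re^{i\theta},0)$ satisfies $Q_\e(F)=\g_0$ for every $\e$.

\begin{lemma}\label{lem:linear}
Let $U(z,p)-Rp$ be $2\pi$-periodic in $p$. Put $H=U_p$, assume that $\varrho=H+H_{pp}>0$, and define
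\[
\theta=\frac{U+U_{pp}}R,\qquad X=(H+iH_p)e^{ip},\qquad \Theta=U_z-R'\theta .
\]
There exists $\zeta$ with $Q_0(X,\zeta)=\g_0$ if and only if
\begin{equation}\label{eq:U}
U_{zz}+k(U+U_{pp})=0\qquad\text{and}\qquad \int_0^{2\pi}\varrho\,\Theta\,dp=0 .
\end{equation}
Given the first condition, the integral is independent of $z$. Moreover, $\zeta_p=\varrho\Theta$. Every solution of $Q_0(F)=\g_0$ on an annulus that is $C^2$-close to the trivial one is of this form.
\end{lemma}

\begin{proof}
We have
\[
|dX|^2=(\varrho\,dp+H_{pz}dz)^2+H_z^2dz^2,\qquad R\,d\theta=\varrho\,dp+(\Theta+H_{pz})\,dz .
\]
Hence $\g_0-|dX|^2=2\,dz\,\varpi$, where
\[
\varpi=\varrho\Theta\,dp+\tfrac12\left(R'^2-H_z^2+\Theta^2+2\Theta H_{pz}\right)dz ,
\]
and we need $\varpi=d\zeta$. Since $\Theta_p=H_z-R'\varrho/R$,
\[
d\varpi=\varrho\,(\Theta_z+R'\theta_z)\,dz\wedge dp=\varrho\,(U_{zz}-R''\theta)\,dz\wedge dp .
\]
So \eqref{eq:U} says that $\varpi$ is closed and has no period.

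For a solution near the trivial one, the curves $X(z,\cdot)$ are strictly convex and have speed $R$. Take for $p$ their normal angle and for $H$ their support function, and set $U=R\theta-H_p$.
\end{proof}

\subsection{The model cap and the filling theorem}

Define $\alpha>1$ by $\alpha(\alpha-1)=1/16$. Fix a small $b>0$ and a profile $R$ on $(-\infty,z_{\rm top}]$ with the following properties.
\begin{enumerate}
\item[(R1)] $R(0)=1$ and $R'(0)=0$. The function $k$ has the sign of $z$, and $k=z^3$ for $|z|\le4b$.
\item[(R2)] Near $z_{\rm top}$, $R^2$ is a positive multiple of $z_{\rm top}-z$.
\item[(R3)] For very negative $z$, $R=a_*(z_*-z)^\alpha$, with constants $a_*>0$ and $z_*$.
\item[(R4)] The solution of $Y''=3kY$ that equals $R^3$ near $z_{\rm top}$ is a multiple of $(z_*-z)^{1/4}$ for very negative $z$.
\end{enumerate}
To construct it, continue the profile given by (R1) upwards by a parabola, and downwards by an exponential followed by a power. At each junction match values and slopes, and smooth, keeping the sign of $R''$. On the last piece $k=-1/(16(z_*-z)^2)$, so $(z_*-z)^{1/4}$ solves $Y''=3kY$. On the exponential piece $k$ is a negative constant, so the line spanned by $(Y,Y')$ rotates through all positions. Thus (R4) holds for a suitable length of that piece.

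Let $D$ be the disc $\{z\ge-4b\}$ in this surface of revolution. We call $\{|z|\le4b\}$ its \textbf{collar}. For a small fixed $a_0>0$, the \textbf{model motion} $F^0_t$, $t\in\R/2\pi\mathbb Z$, is given by Lemma~\ref{lem:linear} with
\[
U^0=Rp+a_0Y(z)\sin(2p+t).
\]
The integral in \eqref{eq:U} vanishes by parity. We take $a_0$ so small that $\varrho\ge R/2$ everywhere and $H_z\le R'/2<0$ for $z\le-b$. Note that $X$ is an immersion wherever $H_z\neq0$.

The model is smooth at the top. Indeed, in terms of $x=Re^{ip}$ we have there
\[
Re^{i\theta}=x\exp\left(-3ia_0\Im(e^{it}x^2)\right),\qquad X=x\left(1+2a_0\Re(e^{it}x^2)-4ia_0\Im(e^{it}x^2)\right).
\]
Integrating $\varpi$ shows that $\zeta$ is a linear combination of $1$, $\Re(e^{it}x^2)$, $\Re(e^{2it}x^4)$ and $|x|^4$. The surface $\Sigma^0$ is embedded, since its horizontal sections are convex curves.

For $F$ near $F^0$ in the collar, let $n$ be the inward normal of $\Sigma$, normalized by $\ip{n,n}=1$, and let $\II_{ij}=n\cdot\partial_{ij}\Sigma$. For $\e>0$ this is the second fundamental form of $f$. Define $c$ and $V$ by
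\begin{equation}\label{eq:cV}
\II=V^{-1}(d\theta-c\,dz)^2+V\det(\II)\,dz^2 .
\end{equation}
For the model, with $\e=0$, we have $n=(-e^{ip},H_z)$ and $\II=\varrho\,(dp^2+k\,dz^2)$. So the curvature of $\Sigma^0$ has the sign of $z$, and on the parabolic circle $z=0$,
\begin{equation}\label{eq:ellipse}
c=\theta_z=-3a_0Y'(0)\sin(2p+t),\qquad V=\varrho=1-6a_0Y(0)\cos(2p+t).
\end{equation}
Since $Y$ is positive, convex and decreasing on $[0,z_{\rm top})$, both coefficients are nonzero. \emph{For each fixed $\theta$, the curve $t\mapsto(c,V)$ therefore runs once around an ellipse, with nonzero speed.}

\begin{theorem}\label{thm:fill}
For every $\delta>0$ there is a neighborhood of $(0,F^0)$ in $\R\times C^\infty(T\times D;\R^3)$ with the following property. Suppose that $(\e,F)$ belongs to it, that $\e>0$, and that $Q_\e(F_t)=\g_0$ on $\{z\le-2b\}$. Then there exist $\tilde F\in C^\infty(T\times D;\R^3)$ and a smooth symmetric tensor $h$ on $D$, independent of $t$, such that
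\[
Q_\e(\tilde F_t)=\g_0+h,\qquad \tilde F=F\ \text{ on }\{z\le-2b\},\qquad \|\tilde F-F^0\|_3\le\delta .
\]
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{A periodic surface and its passes}

Tile the plane by the translates of $[-1,1]^2$. Fix a small $y_0>0$, and set $y_1=y_0^{3/2}$ and $\eta=y_0^3$. Let $m$ be an even $2$-periodic function, smooth and concave on $(0,2)$, with $m(x)=|x|$ for $|x|\le1-\eta$ and $m''(1)<0$. Define
\[
z(x,y)=Z(m(x),m(y)),\qquad Z(x,y)=-(x^2+y^2)^{1/(2\alpha)},\qquad \g_0=dx^2+dy^2 .
\]
Away from the edges of a square, the graph of $z$ is the surface of revolution $R=|z|^\alpha$. The trivial solution is $(x,y,0)$.

We call the rectangle $\Pi=[1-y_1,1+y_1]\times[-y_0,y_0]$, and each of its images under the symmetries of the tiling, a \textbf{pass}. In $\Pi$,
\[
z_{yy}=Z_{yy}<0,\qquad \det\nabla^2z=m'^2\det\nabla^2Z+m''Z_xZ_{yy}<0 .
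\]
The asymptotic lines satisfy $|dy/dx|\le C(1+|m''|^{1/2})$. So, in crossing $\Pi$, they move in the $y$-direction by at most $C(y_1+\sqrt\eta)\ll y_0$. Cauchy data supported in
\[
\Gamma=\{1\}\times(-y_0/2,y_0/2)
\]
thus have no influence near the sides $y=\pm y_0$, and (H) applies to them in $\Pi$.

Since $y_0^2\ll y_1$, the circle of radius $r_0=1-y_1/2$ crosses $\Pi$ from one of these sides to the other. Each square is therefore covered by its central disc $\{r\le r_0\}$, four passes, and four disjoint \textbf{corners}. The corners will move rigidly.

\begin{lemma}\label{lem:pass}
Let $\e\ge0$ be small, and let $\hat F$ be a solution of $Q_\e=\g_0$ on $\Pi$ close to the trivial one. Let $\xi$ be a small element of a fixed finite-dimensional subspace of $C_c^\infty(\Gamma)$ on which $\int_\Gamma z_{yy}\xi=0$. Then there is a solution $F$ on $\Pi$ that is trivial near $y=-y_0$ and equals $\hat F$ near $y=y_0$. It depends smoothly on $(\e,\hat F,\xi)$. If $\hat F$ is trivial, then $(\zeta,\zeta_x)=(\xi,0)+O(|\xi|^2)$ on $x=1$.
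\end{lemma}

\begin{proof}
Let $\chi(y)$ pass from $0$ to $1$ inside $\Gamma$, and let $\chi_1\ge0$ be a nonzero even function in $C_c^\infty(\Gamma)$. Solve Darboux's equation with the data
\[
(\zeta,\zeta_x)=\chi\,(\hat\zeta,\hat\zeta_x)+\left(\xi+a_1\chi_1,\ (a_2+a_3y)\chi_1\right)\qquad\text{on }x=1 .
\]
Then $\zeta=0$ near $y=-y_0$, and $\zeta=\hat\zeta$ near $y=y_0$. Normalize $X$ to be the identity near $y=-y_0$. Near $y=y_0$ it differs from $\hat X$ by a plane motion, which we must make trivial.

Linearize at the trivial solution. Since $z_x=0$ on $x=1$, we have on this line
\[
\partial_y\dot X_2=-z_y\dot\zeta_y,\qquad \partial_y^2\dot X_1=-z_{yy}\dot\zeta_x .
\]
The linearized plane motion is thus given by the three numbers $\int z_{yy}\dot\zeta$, $\int z_{yy}\dot\zeta_x$ and $\int yz_{yy}\dot\zeta_x$. They depend invertibly on $(a_1,a_2,a_3)$, and they do not depend on $\xi$. The implicit function theorem gives the result.
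\end{proof}

Now take $\e=0$ and $\hat F$ trivial, and leave the corners and the other three passes of the square unchanged. Near the circle $r=r_0$, the solution is described by a function $U$ as in Lemma~\ref{lem:linear}. Here $k=-1/(16z^2)$, so the $j$-th Fourier coefficient of $U-Rp$ is a combination of two powers $|z|^\beta$:
\begin{equation}\label{eq:exponents}
\begin{array}{c|cccc}
|j|&0&1&2&\ge3\\ \hline
\beta&\alpha,\ 1-\alpha&0,\ 1&\frac14,\ \frac34&\frac12\pm\frac i4\sqrt{j^2-5}
\end{array}
\end{equation}

\begin{lemma}\label{lem:excite}
After a small change of $z$ inside the passes, preserving its symmetries, there are $\xi_1,\xi_2\in C_c^\infty(\Gamma)$ with $\int z_{yy}\xi_i=0$ having the following property. For $\xi=\tau(\xi_1\cos t+\xi_2\sin t)$, the part of $U$ with exponent $1/4$ is
\[
|z|^{1/4}\left(\tau\sin(2p+t)+O(\tau^2)\right).
\]
\end{lemma}

\begin{proof}
The linearized solution satisfies $[z,\dot\zeta]=0$, with data $(\xi,0)$ on $x=1$. By Lemma~\ref{lem:linear},
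\[
\dot\zeta_\theta=R\dot U_z-R'(\dot U+\dot U_{\theta\theta}).
\]
Hence the term $|z|^\beta e^{2i\theta}$ of $\dot U$, for $\beta=1/4$ or $3/4$, corresponds to a nonzero multiple of $|z|^{\alpha+\beta-1}e^{2i\theta}$ in $\dot\zeta$.

Let $w$ be the real or the imaginary part of $|z|^{\alpha-1/4}e^{2i\theta}$, continued up to $\Gamma$ as a solution of $[z,w]=0$. These two functions are even and odd in $y$, respectively. By Green's formula, the two coefficients belonging to $\beta=1/4$ are nonzero multiples of
\[
m_w(\xi)=\int_\Gamma z_{yy}w_x\xi\,dy .
\]
It suffices to find, for each $w$, an admissible $\xi$ of the same parity with $m_w(\xi)\ne0$. This is an open condition on $z$, so the two cases can be treated in turn.

Suppose that there is no such $\xi$. Then $w_x$ is constant on $\Gamma$. If $w_{yy}$ also vanished on $\Gamma$, then $w$ would be affine in the domain of determinacy of $\Gamma$. This domain meets the region in which $w$ is given by the explicit formula, so that is impossible. We can thus choose an admissible $\xi$ of the right parity for which
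\[
[w,\dot\zeta]=-2z_{xx}w_{yy}\xi''/z_{yy}
\]
is nonzero at some point of $\Gamma$, and hence nearby.

Under a variation $\dot z$ supported near $\Gamma$ in $\{x<1\}$, Green's formula and two integrations by parts give
\[
\dot m_w(\xi)=\pm\int w\,[\dot z,\dot\zeta]=\pm\int\dot z\,[w,\dot\zeta].
\]
As $[w,\dot\zeta]$ is even in $y$, this is nonzero for some even $\dot z$. The symmetric copies of $\dot z$ in the other passes of the square do not meet the support of $\dot\zeta$.
\end{proof}

\subsection{Setting the caps in motion}

Let $L$ be large. Dilate the plane by $a_*L^\alpha$ and replace $z$ by $z_*+Lz$. This preserves the equation $Q_\e=\g_0$, after multiplying $\zeta$ and $\e$ by constants. By (R3), the surface over each central disc now matches the profile $R$, and we replace its tip by the upper part of that profile. We call the resulting smooth surface over one square a \textbf{cell}.

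\begin{lemma}\label{lem:drive}
Let $\e=0$. In one pass of a cell, use the data of Lemma~\ref{lem:excite} with $\tau$ a suitable constant multiple of $L^{1/4-\alpha}$. For large $L$, the solution extends to $\{z\le-b\}$. There $X$ is an immersion and the horizontal sections of the central part are strictly convex. As $L\to\infty$, this solution converges to $F^0$ in $C^\infty(T\times\{-4b\le z\le-b\})$, modulo translations depending on $t$.
\end{lemma}

\begin{proof}
Continue $U$ by the linear equation \eqref{eq:U}, and write $s=z_*-z$. At the circle $r=r_0$, where $s\sim L$, the Cauchy data $(U-Rp,\ s\,\partial_z(U-Rp))$ are $O(\tau L^\alpha)=O(L^{1/4})$, together with all their derivatives in $p$ and $t$. We go through \eqref{eq:exponents} in the region where (R3) holds.
\begin{itemize}
\item The modes $|j|\ge3$ contribute $O(L^{-1/4}s^{1/2})$.
\item By (R4), we can choose the constant in $\tau$ so that the modes $|j|=2$ contribute
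\[
a_0Y\sin(2p+t)+O(\tau s^{1/4}+L^{-1/2}s^{3/4}).
\]
\item The modes $|j|=1$ contribute $O(L^{-3/4}s)$ and a term $O(L^{1/4})$ independent of $z$. The latter only translates $X$.
\item For $j=0$, the linear part of the integral in \eqref{eq:U} is the Wronskian of this mode with $R$. Before the dilation, the coefficient of $|z|^{1-\alpha}$ is therefore $O(\tau^2)$. This mode contributes $O(\tau s^\alpha+L^{-1/2}s^{1-\alpha})$.
\end{itemize}
Apart from the translation, we obtain $U-U^0=O(L^{-1/4}R)$. The same holds after applying $s\partial_z$, $\partial_p$ and $\partial_t$ any number of times. On the remaining bounded interval, up to $z=-b$, equation \eqref{eq:U} is strictly hyperbolic, so the estimate persists. In particular $\varrho>0$ and $H_z<0$, and the convergence follows from Lemma~\ref{lem:linear}.
\end{proof}

We now fix the parameters. Choose $\delta$ in Theorem~\ref{thm:fill} so small that, for small $\e$, every $F$ with $\|F-F^0\|_1\le\delta$ gives an embedding $\Sigma$ of $D$. Then choose $L$ large, and then $\e>0$ small. From now on we work with the Euclidean surfaces $f=(X,\e^{-1}z+\e\zeta)$.

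Suppose that the two corners adjacent to a pass are moved by paths of rigid motions $A(t)$ and $A'(t)$, with $A^{-1}A'$ close to the identity. We deform the pass by applying Lemma~\ref{lem:pass}, with $\hat F$ given by $A^{-1}A'$, and composing with $A$. We call the pass \textbf{driven} if $\xi$ is as in Lemma~\ref{lem:drive}. In all other passes we take $\xi=0$.

\begin{proposition}\label{prop:cell}
There is a $C^\infty$-neighborhood $\mathcal V$ of the constant path at the identity with the following property. Move the four corners of a cell by paths in $\mathcal V$, and deform its passes as above, exactly one of them being driven. Then this deformation extends over the central disc to a smooth isometric motion of the cell, for some metric.
\end{proposition}

\begin{proof}
By (H), Darboux's equation can be solved from $r=r_0$ to $z=-b$. The solution is as close as we wish to that of Lemma~\ref{lem:drive}, provided that $\e$ and then $\mathcal V$ are small. The map $X$ is single-valued, because it is so near $r=r_0$. Remove the translation, and interpolate with $F^0$ in $\{-2b\le z\le-b\}$ by a fixed cutoff. Apply Theorem~\ref{thm:fill}, and restore the translation.
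\end{proof}

The two cells adjacent to a driven pass see mirror images of the same linearized data, so the proposition applies to both.

Consider the plane tiled by dominoes, with the middle pass of each domino driven and all corners at rest. Allow the caps to be arbitrary $C^1$ continuations within distance $\delta$ of the translated model. We call such a surface a \textbf{flat configuration}.

Flat configurations are embedded. Indeed, the part $\{z\le-2b\}$ is embedded for $\e=0$: outside the central discs it is close to a graph, and above them its horizontal sections are convex curves lying over distinct squares. This persists for small $\e$. The discs $D$ are embedded and far apart. Finally, $\{z\le-4b\}$ and $\{z\ge-2b\}$ are separated by height.

\subsection{Assembling the cells}

Represent $\M$ as a union of equal Euclidean squares glued edge to edge. This gives a flat metric away from finitely many vertices.

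We first modify $u_t$ so that it moves a neighborhood of each vertex rigidly. In a chart centered at the vertex, write $du_t(0)=O_tS_t$, with $O_t$ isometric and $S_t$ positive definite. Precompose $u_t$ with the time-one flow of the vector field $-(\log S_t)x$, cut off outside a small disc. On a much smaller disc, replace the result by its affine part, which is a $C^1$-small change. These modifications are uniformly small and preserve the embeddings.

Choose \textbf{blocks} around the vertices, inside these neighborhoods, that are unions of squares of a subdivision. Let $\g_1$ be a smooth metric on $\M$ with $\g_1>u_t^*\euc$ for all $t$. We take it to be a constant multiple of the flat metric outside a compact subset of the interior of the blocks.

Given $j$ and $\eta_1>0$, Lemma~\ref{lem:NK} provides immersions $v_t$, uniformly close to $u_t$ and embedded for $t\in T_0$, such that
\[
|\partial_t^i(v_t^*\euc-\g_1)|<\eta_1,\qquad 0\le i\le j .
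\]
They still move a neighborhood of each block rigidly.

Subdivide each square outside the blocks into $2n\times2n$ small squares, and group these into dominoes. Identify each small square with a scaled copy of the cell, by a diffeomorphism that is the vertical projection near the boundary. At a vertex $q$ of the small squares, let $A_q(t)$ be the isometry $T_q\M\times\R\to\R^3$ that takes the origin to $v_t(q)$, and whose linear part is the orthogonal polar factor of $dv_t(q)\oplus\mathfrak n_t(q)$. Here $\mathfrak n_t$ is the unit normal, which exists because $\M$ is orientable. Place all the corners at $q$ by means of $A_q(t)$.

Measure lengths in units of the mesh, and identify nearby tangent spaces using the flat structure. For vertices $q,q'$ of one small square, the path $A_q^{-1}A_{q'}$ is then within
\[
C_j\eta_1+C(v,j)/n
\]
of the identity in $C^j(T)$. We can thus choose $j$ and $\eta_1$, then $v$, and finally $n$, so that all these paths lie in $\mathcal V$. Drive the middle pass of each domino, and apply Proposition~\ref{prop:cell} to each cell, in the frame of one of its corners. We obtain a smooth isometric motion of the complement of the blocks.

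Along the boundary of a block, the relative positions of the corners do not depend on $t$, and no pass is driven. A thin neighborhood of this boundary therefore moves rigidly with the block. On the scale of the mesh, it is $C^1$-close to a normal graph over $v_t$. Inside the block we interpolate to that graph, and then cut off its height to zero. This gives a smooth isometric motion $f_t$ of $\M$, with $|f_t-v_t|\le C/n$.

It remains to check injectivity for $t\in T_0$. Since $v_t$ is an embedding, two points with the same image under $f_t$ lie within a bounded number of mesh lengths of each other when $n$ is large. This number depends only on the fixed proportions of the cell. Suppose that such pairs exist along a sequence with $\eta_1\to0$, with $n\to\infty$ sufficiently fast. Rescale around them. The caps are bounded in $C^3$, so a subsequence converges in $C^1$ to part of a flat configuration, continued by a graph over any adjacent block. This limit is an embedding, a contradiction. \qed

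\section{Proof of Theorem~\ref{thm:fill}}\label{sec:fill}

\subsection{The iteration}

It suffices to prove the conclusion for all but finitely many terms $(\e,F^{\rm in})$ of a given sequence converging to $(0,F^0)$. Constants may depend on this sequence, but not on the term. We may assume that $\delta$ is small.

For positive integers $\mu$ and $N$, we consider smooth pairs $(F,h)$, with $h$ independent of $t$, such that
\begin{equation}\label{eq:adm}
\begin{gathered}
F=F^{\rm in}\ \text{ on }\{z\le-2b\},\qquad h=0\ \text{ on }\{z\le1/\mu\},\\
\|F\|_{2N+1}+\|h\|_{2N+1}\le\mu^N,\qquad \|Q_\e(F)-\g_0-h\|_0\le\mu^{-N}.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:step}
There are integers $K$ and $N_0$, and numbers $\mu_N$, with the following property. Suppose that \eqref{eq:adm} holds with $N\ge N_0$ and $\mu\ge\mu_N$, and that
\begin{equation}\label{eq:near}
\e+\|F-F^0\|_{20}+\|h\|_{20}\le\delta .
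\end{equation}
Then there is a pair $(F',h')$ satisfying \eqref{eq:adm} both for $(\mu^K,N)$ and for $(\mu^K,N+1)$, such that
\[
\|F'-F\|_j+\|h'-h\|_j\le\mu^{Kj-N/4},\qquad 0\le j\le N .
\]
\end{proposition}

The theorem follows. We may assume that $N_0\ge100K$. Fix a large $\mu$. Far enough along the sequence, $(F^{\rm in},0)$ satisfies \eqref{eq:adm} with $N=N_0$, and \eqref{eq:near} with $\delta/2$. Apply the proposition repeatedly, raising $N$ by one whenever the new value of $\mu$ exceeds $\mu_{N+1}$. The increments in $C^{20}$ sum to less than $\delta/2$, so \eqref{eq:near} persists. Since $N\to\infty$, the increments are summable in every $C^j$. The limit is a smooth exact solution.

In the proof of the proposition we use the following conventions. A function has \textbf{size $A$ and frequency $\mu$} if its $C^j$ norm is at most $C_jA\mu^j$ for every $j$. Multiplicative constants may depend on $N$, but exponents, denoted by $C$, do not. A term is \textbf{negligible} if its size is $\mu^{-N'}$, where $N'$ can be prescribed as large as we wish. Each iteration below is stopped after finitely many steps, once its remainder is negligible, and that remainder is left in the final error.

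We begin by mollifying $F-F^{\rm in}$ and $h$ at scale $1/\mu$, with a kernel having $2N$ vanishing moments. In the collar we take the kernel one-sided in $z$, so that the first line of \eqref{eq:adm} is preserved. The change is $O(\mu^{j-N-1})$ in $C^j$, for $j\le N$. Afterwards $F$, $h$ and their first twenty derivatives have size $1$ and frequency $\mu$. By interpolation, the error $Q_\e(F)-\g_0-h$ has size $\mu^{1-N}$ and frequency $\mu$.

We also record that the Gauss and Codazzi equations are uniform in $\e$. In the collar, the inverse of the metric $\e^{-2}dz^2+Q$ is a smooth function of $(\e^2,Q)$. Hence its Christoffel symbols, and by Gauss' equation also $\det\II$, are smooth functions of $\e^2$ and the $2$-jet of $Q$. For $Q=\g_0$, the Christoffel symbols are $O(z^4)$, and
\begin{equation}\label{eq:gauss}
\det\II=\frac{z^3R^2}{1+\e^2R'^2}=z^3\left(1+O(z^5)\right).
\end{equation}

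\subsection{Solving on each side of the parabolic circle}

Let $D_\pm=D\cap\{\pm z\ge0\}$.

\begin{lemma}\label{lem:sides}
Let $E$ be a symmetric tensor on $T\times D_\pm$, of size $A$ and frequency $\mu$, vanishing for $z\le-2b$. There is a field $W$ of size $\mu^CA$ and frequency $\mu$, vanishing for $z\le-2b$, such that $\cL W-E$ has size $\mu^{C-N}A$ and frequency $\mu$.
\end{lemma}

\begin{proof}
\emph{Reduction to a scalar equation.} Let $Z=z+\e^2\zeta+5b>0$, and set
\[
\tilde\Sigma=Z^{-1}(X,1),\qquad \tilde W=Z^{-1}(W',-W'\cdot X-wZ).
\]
Direct differentiation gives $d\tilde\Sigma\cdot d\tilde W=Z^{-2}d\Sigma\cdot dW$. Since $R'\le0$ and $a_0$ is small, $X/Z$ is an immersion of $D$. So \eqref{eq:SV} applies to $\tilde\Sigma$. Given an approximate solution of this scalar equation, the other two components are found by applying the Poincar\'e lemma twice. We integrate radially, from the top in $D_+$ and from the outer boundary in $D_-$. The remainder is controlled by that of the scalar equation.

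A projective map multiplies the second fundamental form by a nonzero function. The scalar equation is thus $\operatorname{div}(\mathsf a\,dw)=E_1$, where $E_1$ has size $\mu^CA$ and $\mathsf a$ is proportional to $\operatorname{cof}\II$. It is uniformly elliptic in $D_+$ away from $z=0$. In the collar, choose coordinates $(z,y)$, depending on $t$, in which $\partial_z+c\,\partial_\theta$ becomes $\partial_z$. By \eqref{eq:cV}, \eqref{eq:gauss} and the vanishing of $h$ for $z\le0$, we may assume that
\[
\mathsf a(dw,dw)=\rho\,(w_z^2+z^3q\,w_y^2),
\]
after changing $\mathsf a$ by a term of size $\mu^{C-N}$. Here $\rho$ and $q$ are positive and bounded away from zero. They and their first two derivatives have size $1$ and frequency $\mu$. This change accounts for the remainder in the statement.

Below, $\partial^\gamma$ denotes derivatives in $(y,t)$.

\emph{The hyperbolic side.} Solve the Cauchy problem with zero data at $z=-2b$. Let
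\[
\mathsf E_j(z)=\sum_{|\gamma|\le j}\mu^{-2|\gamma|}\int\left(|\partial^\gamma w|^2+|\partial^\gamma w_z|^2+|z|^3q\,|\partial^\gamma w_y|^2\right)dy .
\]
In the equation and in its commutators with $\partial^\gamma$, each term containing $w_y$ or $w_{yy}$ carries the factor $z^3$. Moreover, $|z|^3$ decreases as $z\uparrow0$. Hence
\[
\mathsf E_j'\le C_j(\mathsf E_j+\mu^CA^2).
\]
Gronwall's inequality bounds the tangential derivatives up to $z=0$. The equation then bounds the derivatives in $z$.

\emph{The elliptic side.} Extend the coordinate change from a smaller collar to $D_+$, so that $\partial_y$ is a smooth vector field on $D_+$. Near $z=0$, replace $z^3$ by $z^3+\eta'$, where $\eta'>0$, and solve the Dirichlet problem with zero data.

Uniformly in $\eta'$, we have $\int w^2\le C\int\mathsf a(dw,dw)$, by integration in $z$ and ellipticity in the interior. The Lie derivatives of $\mathsf a$ satisfy $|\partial^\gamma\mathsf a|\le C_\gamma\mu^{|\gamma|}\mathsf a$ as quadratic forms. Differentiating the equation and testing with $\partial^\gamma w$, we obtain by induction
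\[
\int\mathsf a(d\partial^\gamma w,d\partial^\gamma w)\le C_\gamma\mu^{2|\gamma|+C}A^2 .
\]
The remaining derivatives are bounded using the equation in the collar, and interior elliptic estimates elsewhere. Let $\eta'\to0$.

On both sides, the Sobolev inequality costs only a fixed power of $\mu$.
\end{proof}

We apply the lemma repeatedly to the error in \eqref{eq:expand}, keeping $\cL$ fixed. Each application gains a factor $\mu^{C-N}$. We obtain maps $F_\pm$ on $D_\pm$ such that $F_\pm-F$ has size $\mu^{C-N}$ and frequency $\mu$, and $Q_\e(F_\pm)-\g_0-h$ is negligible. The rest of the proof joins these two maps.

\subsection{Thin layers}

Set
\[
M=\mu^{K_1},\quad d=M^{-K_2},\quad \ell=d^{20},\quad \Lambda=\ell^{-2},\quad \lambda=\Lambda^{K_3},\quad \mu^K=\lambda^3 .
\]
The integers $K_1,K_2,K_3,N_0$ are chosen large, in this order.

We work in the strip $|z|\le12d$, where $h=0$. Extend $F_-$ to the strip by extending $F_--F$. By Taylor's formula and $d\mu\le1/\mu$, the error $Q_\e(F_-)-\g_0$ is negligible throughout the strip. From now on $\cL$, $n$, $\II$, $c$ and $V$ refer to $F_-$. We write $c_0$ and $V_0$ for the values of $c$ and $V$ at $z=0$. Let $I$ be a fixed interval containing the range of $c$ well inside it.

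We describe a field $W$ by $P=W\cdot d\Sigma$ and $w_\perp=\ip{W,n}$. This change of variables is invertible, uniformly in $\e$. Gauss' formula for $f$ gives
\begin{equation}\label{eq:LP}
\cL W=2\sym\nabla P-2w_\perp\II ,
\end{equation}
where $\nabla$ is the Levi-Civita connection of $f$.

\paragraph{Slow functions}
Let $\sigma=z-\ell\,c(z,\theta,t)$, and use $(\sigma,\theta)$ as coordinates. We denote by $\cS(A)$ the class of functions of the form $\mathsf u(\sigma,\theta,t,c_0(\theta,t))$, where $\mathsf u(\sigma,\theta,t,\gamma)$ is defined for $\gamma\in I$ and satisfies
\[
|\partial_\sigma^i\,\partial_t^j\,\partial_{\theta,\gamma}^{\,l}\,\mathsf u|\le C_{ijl}\,A\,\Lambda^i\mu^jM^l .
\]
This class contains all functions of size $A$ and frequency $\mu$, and sizes multiply under products. The derivative $\partial_\theta$ at fixed $\sigma$ costs a factor $M$. Any first derivative costs at most $\Lambda$. Integration in $\sigma$ across the strip gains a factor $d$.

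The purpose of the variable $\gamma$ is that the next lemma can be applied repeatedly without increasing $M$.

\begin{lemma}\label{lem:hermite}
Let $q_1,q_2\in\cS(A)$ be independent of $\sigma$. There are functions $\Psi_0,\dots,\Psi_3$ on $S^1\times I$, of size $M^CA$ and frequency $M$, such that
\[
\mathsf h(\theta,c,V)=\sum_{j=0}^3V^j\Psi_j(\theta,c)
\]
satisfies $(\mathsf h_V,\mathsf h_c)=(q_1,q_2)$ at $(\theta,c_0(\theta,t),V_0(\theta,t))$, for all $\theta$ and all $t\in T$.
\end{lemma}

\begin{proof}
Extend $(c_0,V_0)$ to $t\in\R/2\pi\mathbb Z$, keeping it $C^{10}$-close to \eqref{eq:ellipse}. For each $\theta$, the function $c_0$ has exactly two critical points, both non-degenerate. By the Morse lemma, there is an angle $\tau(\theta,t)$, which is a coordinate on the $t$-circle, such that
\[
c_0=\bar c(\theta)+\hat c(\theta)\cos\tau .
\]
By Whitney's theorem on even functions \cite{Whi43}, every smooth periodic function of $\tau$ has the form
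\begin{equation}\label{eq:whitney}
G_0(\cos\tau)+G_1(\cos\tau)\sin\tau ,
\end{equation}
where $j$ derivatives of $G_0$ and $G_1$ are bounded by $2j+1$ derivatives in $\tau$. These two operations turn frequency $\mu$ into frequency $\mu^C\le M$.

Apply them to a function $\mathsf u(\theta,t,\gamma)$, extended periodically in $t$, with $\gamma$ as a parameter. Then set $\gamma=\bar c+\hat c\cos\tau$. It follows that each $\sigma$-independent function in $\cS(A)$ has the form \eqref{eq:whitney}, where $G_0$ and $G_1$ have size $M^CA$ and frequency $M$ as functions of $(\theta,\cos\tau)$.

In particular $V_0=v_0+v_1\sin\tau$, and $v_1$ is bounded away from zero by \eqref{eq:ellipse}. The coordinates
\[
x=(c-\bar c)/\hat c,\qquad y=(V-v_0(\theta,x))/v_1(\theta,x)
\]
take the curve $(c_0,V_0)$ to the unit circle, and they are affine in $V$. So we must find a function, cubic in $y$, whose gradient along an arc of the unit circle is a given vector field $q$ with components of the form \eqref{eq:whitney}.

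Let $G_0+G_1y$ be the tangential component of $q$. We claim that it has a primitive in $\tau$ of the same form and the same frequency. For $G_1y$, take $-\int G_1\,dx$. The mean value $\bar G(\theta)$ of $G_0(\cos\tau)$ has the primitive $\bar G\cdot(\tau(\theta,t)-\tau(\theta,0))$. For $t\in T$, the second factor has the form \eqref{eq:whitney} with frequency $\mu^C$. Finally, $G_0-\bar G$ has the primitive $\tilde G(x)\,y$, where
\[
\tilde G(x)=\frac1{\sqrt{1+x}}\int_0^1\frac{G_0(x')-\bar G}{\sqrt{1+x'}}\,\frac{ds}{\sqrt s},\qquad x'=1-s(1-x).
\]
This formula gives frequency $M$ for $x\ge-1/2$. Since the mean value is zero, the symmetric formula based at $x=-1$ does so for $x\le1/2$.

Let $\mathsf h_1$ be the resulting primitive, which is affine in $y$. Along the arc, $q-\nabla\mathsf h_1$ is normal to the circle, so it equals $(G_2(x)+G_3(x)y)\,(x,y)$, with $G_2,G_3$ of frequency $M$. Take
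\[
\mathsf h=\mathsf h_1+\tfrac12(x^2+y^2-1)(G_2+G_3y),
\]
and extend its coefficients to $c\in I$.
\end{proof}

\paragraph{The mean strain of a ripple}
Let $\omega_*$ be a large constant, fixed below. We use nine \textbf{layers}
\[
z=z_l+\ell\omega,\qquad |\omega|\le2\omega_*,\qquad z_l=(l+1)d,\quad l=1,\dots,9 .
\]
In each layer let $\phi=\theta-\ell\omega^2/2$, so that $d\phi=d\theta-\omega\,dz$. The level lines of $\phi$ are tangent to $\partial_z+\omega\partial_\theta$. Put $\kappa=\sqrt{\det\II}$ and $\nu=\omega-c=(\sigma-z_l)/\ell$. The value of $\II$ on that tangent vector is
\[
\Delta=(\nu^2+\kappa^2V^2)/V .
\]
Since $\nu$ depends only on $\sigma$, we have $1/\Delta\in\cS(d^{-3})$ near the layers.

A \textbf{weight of size $A$} is a collection $\beta=(\beta_l(\theta,\omega))$ of functions of size $A$ and frequency $M$, supported in $|\omega|\le2\omega_*$. We regard it as a function on the strip, supported in the layers. It does not depend on $t$. It belongs to $\cS(A)$, because $\omega=\nu+c_0+(c-c_0)$ and $c-c_0=O(d)$. Define
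\[
\cB\beta=\beta\,\Delta^{-2}\,d\phi^2 .
\]
We will see that for $\beta\ge0$ this is the mean strain of a ripple forced by a $t$-independent change of metric. The next lemma says that such strains account for every error, and that the sign condition can be met.

\begin{lemma}\label{lem:control}
There are $\omega_*$ and a compact interval $I'\subset(-\omega_*,\omega_*)$, independent of $\mu$, for which the following holds.
\begin{enumerate}
\item[(a)] Let $E\in\cS(A)$ be supported in $d/3\le\sigma\le11d$. There are $W\in\cS(\Lambda^CA)$ and a weight $\beta$ of size $\Lambda^CA$, supported in $\omega\in I'$, such that $\cL W+\cB\beta-E$ is negligible.
\item[(b)] There are $W^0\in\cS(\Lambda^C)$ and a weight $\beta^0\ge0$ such that $\cL W^0+\cB\beta^0$ is negligible. Moreover, $\beta^0\ge1/2$ for $\omega\in I'$, and $\sqrt{\beta^0}$ is a weight of size $1$.
\end{enumerate}
The fields are supported within $O(\ell)$ of the smallest $\sigma$-interval containing the layers and the support of $E$.
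\end{lemma}

\begin{proof}
\emph{Step 1: the obstruction to solving $\cL W=E$.} Let $e=\partial_z+c\,\partial_\theta$. By \eqref{eq:cV} and \eqref{eq:gauss}, Codazzi's equations give, up to negligible terms,
\begin{equation}\label{eq:codazzi}
e\,c=O(z^3),\qquad e\,V=c_\theta V+O(z^3).
\end{equation}
Put $P_1=2P(e)$, $P_2=-2P(\partial_\theta)$, and
\[
[E]=\left(E(e,e)-V^2\det(\II)\,E_{\theta\theta},\ -2E(e,\partial_\theta)\right).
\]
Note that $[\II]=0$. By \eqref{eq:LP}, the $\theta\theta$-component of $\cL W=E$ determines $w_\perp$, and the other two components read
\begin{equation}\label{eq:system}
eP_1=[E]_1+O(z^3),\qquad eP_2-c_\theta P_2-\partial_\theta P_1=[E]_2+O(z^3).
\end{equation}
Here $O(z^3)$ stands for linear terms in $P$ and $\partial_\theta P$ whose coefficients vanish to third order in $z$, up to negligible terms.

In the coordinates $(\sigma,\theta)$, this is an evolution system in $\sigma$, whose coefficients differ by $O(\ell)$ from those in $(z,\theta)$. Solve it by Picard iteration, with $P=0$ above the support of $E$. Each iteration gains a factor $dM$, so we obtain a solution in $\cS$ up to a negligible error. Define
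\[
\cO(E)=-(P_1,P_2)|_{\sigma=0}.
\]
If $\cO(E)$ is negligible, the same iteration started from $\sigma=0$ shows that $P$ is negligible below the support of $E$, where we may cut it off. For (a), it therefore suffices to solve $\cO(\cB\beta)=\cO(E)$ up to a negligible term.

Let $\cU(z)$ be the formal propagator of the homogeneous system from level $z$ to level $0$. It is a power series in $z$ whose coefficients are differential operators in $\theta$. By \eqref{eq:codazzi} and \eqref{eq:system}, the following formulas hold modulo $O(z^4)$. Along the line $\theta=y+z\,c_0(y,t)$, and with $J=1+z\,\partial_yc_0$,
\begin{equation}\label{eq:rulings}
c=c_0,\qquad V=JV_0,\qquad \cU(z)(P_1,P_2)=\left(P_1,\ \frac{P_2-z\,\partial_yP_1}J\right).
\end{equation}
Indeed, without the terms $O(z^3)$, the homogeneous system in the coordinates $(z,y)$ is $\partial_zP_1=0$ and $\partial_z(P_2/J)=J^{-2}\partial_yP_1$.

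\emph{Step 2: the contribution of one layer.} Let $\beta(z,\theta,\omega)$ have size $1$ and frequency $M$, and let it be supported in $|\omega|\le2\omega_*$. For $\Im\mathsf w>0$ define
\[
\Phi(\mathsf w)=\int\frac{\beta(\omega)\,d\omega}{(\omega-\mathsf w)^2}.
\]
This function is smooth up to the real axis, with size $M^C$ and frequency $M$. Its boundary value is $\varphi+i\psi$, where
\[
\varphi=-\pi|\partial_\omega|\beta,\qquad \psi=\pi\beta',
\]
and primes denote derivatives in $\omega$.

Place $\beta(z_l,\cdot,\cdot)$ in the layer $l$ alone. Since $d\phi(e)=-\nu$,
\[
[\cB\beta]=V^2\beta\,\frac{(\nu^2-\kappa^2V^2,\ 2\nu)}{(\nu^2+\kappa^2V^2)^2}.
\]
Freeze $c$, $V$, $\kappa$ and the propagator at $z=z_l$, and integrate in $\nu$. We obtain
\[
\ell^{-1}\cO(\cB\beta)=\cU(z_l)\left(V^2\Re\Phi,\ \frac V\kappa\Im\Phi\right),\qquad \Phi=\Phi(c+i\kappa V),
\]
with an error in $\cS(\ell d^{-7}M^C)$.

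Let $\cD=(V^2\partial_V,V\partial_c)$, and define
\begin{equation}\label{eq:Psi}
\Psi_0'=\psi,\qquad \Psi_1=\varphi,\qquad \Psi_2=-\tfrac12\psi',\qquad \Psi_3=-\tfrac16\varphi'' .
\end{equation}
Taylor expansion in $\kappa$ gives
\[
\left(V^2\Re\Phi,\ \frac V\kappa\Im\Phi\right)=\sum_{j=0}^3\kappa^{j-1}\cD\left(V^j\Psi_j(c)\right)+\cS(\kappa^3M^C).
\]
Now use $\kappa=z^{3/2}(1+O(z^5))$, and expand in $z$:
\begin{equation}\label{eq:layer}
\ell^{-1}\cO(\cB\beta)=\sum_{s\in\mathcal E}z_l^{\,s}\,\cO_s+\cS(d^{7/2}M^C),\qquad \mathcal E=\{-\tfrac32,-\tfrac12,\tfrac12,\tfrac32,\tfrac52\}\cup\{0,1,2,3\}.
\end{equation}
The coefficients $\cO_s$ do not depend on $l$. For half-integer $s$ they depend only on $\psi$, and for integer $s$ only on $\varphi$. In both cases only the values for $\omega\in I$ enter.

Four of them can be computed. Suppose that, for $\omega\in I$, the function $\psi$ depends only on $(\theta-\omega z,\omega)$. By \eqref{eq:rulings}, the term $\cU(z)(0,V\psi)$ is then independent of $z$ modulo $O(z^4)$. In particular it has no cubic term, so
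\begin{equation}\label{eq:half}
\cO_{-3/2}=\cD\Psi_0|_{z=0},\qquad \cO_{3/2}=\cD(V^2\Psi_2)|_{z=0}.
\end{equation}
Suppose instead that $\varphi$ depends only on $(\theta-\omega z,\omega)$. Along the lines in \eqref{eq:rulings}, $\varphi$ is then constant and $\varphi'$ is affine in $z$. Both $J^2V_0^2\varphi'$ and $\partial_y(J^2V_0^2\varphi)$ are divisible by $J$. Hence $\cU(z)(V^2\varphi,V^2\varphi')$ is a polynomial of degree at most two, modulo $O(z^4)$, and
\begin{equation}\label{eq:integer}
\cO_0=\cD(V\Psi_1)|_{z=0},\qquad \cO_3=\cD(V^3\Psi_3)|_{z=0}.
\end{equation}
This is the reason for choosing $k=z^3$ in (R1).

\emph{Step 3: proof of (a).} We can prescribe either $\psi$ or $\varphi$ on $I$, using a function $\beta$ supported in a fixed interval $I'$ and losing a fixed number of derivatives. For $\psi$, integrate and cut off. For $\varphi$, extend it to a compactly supported function of mean zero, apply $-(\pi|\partial_\omega|)^{-1}$, and cut off far away. The resulting error on $I$ is given by a smoothing operator of small $L^2$ norm, and is removed by a Neumann series.

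The generalized Vandermonde matrix $\left((l+1)^s\right)_{1\le l\le9,\ s\in\mathcal E}$ is invertible. So for each $s\in\mathcal E$ there are constants $m_l$ such that the weight $\ell^{-1}d^{-s}m_l\,\beta(z_l,\cdot,\cdot)$ contributes
\[
\cO_s+\cS(d^{1/2}M^C).
\]
Let a pair $q\in\cS(A)$ be given. Lemma~\ref{lem:hermite} writes it as $\sum_j\cD(V^j\Psi_j)$. For each $j$, solve \eqref{eq:Psi} for $\psi$ or $\varphi$ at $z=0$, and extend the solution as a function of $(\theta-\omega z,\omega)$. Select the corresponding coefficient in \eqref{eq:half} or \eqref{eq:integer}. The sum of these four weights has size $\ell^{-1}d^{-3}M^CA$, and it satisfies
\[
\cO(\cB\beta)-q\in\cS(d^{1/2}M^CA)\subset\cS(d^{1/4}A).
\]
Iterating this makes the remainder negligible, which proves (a).

\emph{Step 4: proof of (b).} Let $\chi\ge0$ be a cutoff function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For the function $\chi(\omega/\omega_*)^2$ we have $\psi=0$ on $I$, and $\varphi=O(1/\omega_*)$ in every $C^j(I)$. By Step 3, there is a function $\tilde\beta=O(1/\omega_*)$, supported in $I'$, having the same $\varphi$ on $I$.

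Choose $m_l$ so that $\sum_l(1-m_l)(l+1)^s=0$ for the integers $s\in\mathcal E$, and $\sum_lm_l(l+1)^s=0$ for the half-integers $s\in\mathcal E$. By \eqref{eq:layer}, the weight
\[
\chi(\omega/\omega_*)^2-m_l\tilde\beta(\omega)
\]
has its obstruction in $\cS(\ell d^{7/2}M^C)$. By Step 3, this is cancelled by a weight of size $d^{1/2}M^C$ supported in $I'$. For large $\omega_*$, the sum of these two weights is the required $\beta^0$.
\end{proof}

\subsection{Ripples and completion of the step}

We now allow slow functions to depend, as trigonometric polynomials, on the fast variable $\vartheta=\lambda\phi$. This variable is well defined modulo $2\pi$, since $\lambda$ is an integer. All nonzero harmonics will be supported in the layers. The \textbf{mean} of such a function is its mean in $\vartheta$.

\paragraph{Oscillating errors}
By \eqref{eq:LP}, the operator $\cL$ acts on these functions by
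\[
2\,d\phi\,(\lambda\partial_\vartheta P)-2w_\perp\II+2\sym\nabla P ,
\]
where the last derivative is taken at fixed $\vartheta$. Suppose that $E$ has mean zero. The first two terms can be made equal to $E$ algebraically. Evaluation on $\partial_z+\omega\partial_\theta$ gives
\[
w_\perp=-\frac{E(\partial_z+\omega\partial_\theta,\ \partial_z+\omega\partial_\theta)}{2\Delta},
\]
and the other two components determine $\lambda\partial_\vartheta P$. The third term is then smaller than $E$ by a factor $\Lambda^C/\lambda$. Iterating, we obtain a linear operator $\cG$, costing $\Lambda^C$ and preserving supports, such that $\cL\cG E-E$ is negligible.

For a weight $a$, define
\[
h^a=\frac{\sqrt8}\lambda\,a\sin\vartheta\;dz^2,\qquad W^a=\cG h^a .
\]
\emph{The tensor $h^a$ does not depend on $t$.} If $a$ has size $A$, then
\[
dW^a=-\sqrt2\,\frac a\Delta\cos\vartheta\;n\,d\phi+\cS(\Lambda^CA/\lambda).
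\]
Hence, for weights $a$ and $a'$ of sizes $A$ and $A'$,
\begin{equation}\label{eq:mean}
\text{the mean of }\ \ip{dW^a,dW^{a'}}\ \text{ is }\ \cB(aa')+\cS(\Lambda^CAA'/\lambda).
\end{equation}

\paragraph{The first approximation}
Let $\chi_0$ pass from $0$ to $1$ in the interval $[1/2,1]$, and put
\[
W_*=\chi_0(z/d)\,(F_+-F_-).
\]
The map $F_-+W_*$ joins $F_-$ to $F_+$. Up to a negligible term, its error is supported near $d/2\le z\le d$ and belongs to $\cS(\Lambda^C\mu^{-N})$.

Set $B=\lambda\mu^{-N}$. By the choice of $N_0$, the number $B$ is smaller than any fixed power of $1/\lambda$ that we need. We look for a solution $F_-+W^a+\hat W$, where $a$ is a weight of size $B^{1/2}$ with $a^2\ge B/4$ for $\omega\in I'$, and $\hat W\in\cS(\lambda B)$. We must make the error
\[
E=Q_\e(F_-+W^a+\hat W)-\g_0-h^a
\]
negligible.

Start with $a=\sqrt{B\beta^0}$ and $\hat W=W_*+BW^0$. By \eqref{eq:expand}, \eqref{eq:mean} and Lemma~\ref{lem:control}(b), the mean of $E$ belongs to $\cS(B\lambda^{-1/2})$. Its oscillating part belongs to $\cS(\Lambda^CB)$. Subtract from $\hat W$ the image of this oscillating part under $\cG$. The new quadratic terms belong to $\cS(\lambda^CB^{3/2})$. So now $E\in\cS(B\lambda^{-1/2})$, up to negligible terms.

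\paragraph{Improving the approximation}
Suppose that $E\in\cS(A)$, with $A\le B\lambda^{-1/2}$. Apply Lemma~\ref{lem:control}(a) to the mean of $-E$, obtaining $W$ and $\beta$. Add $W$ to $\hat W$, and replace $a$ by
\[
a'=\sqrt{a^2+\beta}.
\]
The weight $\beta$ is supported in $I'$ and has size $\Lambda^CA\ll B$. Hence $a'-a$ is a weight of size $\Lambda^CAB^{-1/2}$. The main change in the quadratic part of $E$ is
\[
\ip{dW^{a'-a},\,dW^{a'+a}}\in\cS(\Lambda^CA).
\]
By \eqref{eq:mean}, its mean is $\cB\beta+\cS(\Lambda^CA/\lambda)$. Together with $\cL W$, it cancels the mean of $E$ to this accuracy. All the other new quadratic terms belong to $\cS(\lambda^CB^{1/2}A)$. We remove the oscillating part of the error with $\cG$, which again creates only terms in $\cS(\lambda^CB^{1/2}A)$.

The new error thus belongs to $\cS(A\lambda^{-1/2})$. The changes in $a^2$ and $\hat W$ decrease geometrically, so the conditions on them persist. Supports grow only by $O(\ell)$. After finitely many repetitions, $E$ is negligible.

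\paragraph{Conclusion}
Define $F'=F_-$ on $D_-$, $F'=F_-+W^a+\hat W$ for $0\le z\le12d$, and $F'=F_+$ on the rest of $D_+$. These definitions fit together smoothly. Let $h'=h+h^a$. This tensor does not depend on $t$, and it vanishes for $z\le d$, in particular for $z\le\mu^{-K}$. Also $F'=F^{\rm in}$ on $\{z\le-2b\}$.

The changes made since the mollification have size $\Lambda^CB^{1/2}\le\mu^{-N/3}$ and frequency $\lambda$. This gives the estimate of the increments in Proposition~\ref{prop:step}. For $N_1\in\{N,N+1\}$ and large $\mu$, it also gives
\[
\|F'\|_{2N_1+1}+\|h'\|_{2N_1+1}\le C_N\lambda^{2N_1+1}\le\mu^{KN_1}.
\]
Finally, $Q_\e(F')-\g_0-h'$ is negligible, so its $C^0$ norm can be made smaller than $\mu^{-K(N+1)}$. This proves Proposition~\ref{prop:step}, and with it Theorem~\ref{thm:fill}. \qed

\appendix

\section{Corrugations with a parameter}\label{sec:NK}

The following is one stage of the construction of \cite{Nas54,Kui55}. We include the proof because we need derivatives in $t$.

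\begin{lemma}\label{lem:NK}
Let $u_t$ and $T_0$ be as in Theorem~\ref{thm:main}, and let $\g_1$ be a metric with $\g_1>u_t^*\euc$ for all $t$. For every $j$ and every $\eta_1>0$ there is a smooth family of immersions $v_t$, embedded for $t\in T_0$, such that
\[
|v_t-u_t|<\eta_1,\qquad |\partial_t^i(v_t^*\euc-\g_1)|<\eta_1\quad\text{for }0\le i\le j .
\]
Every open set that is moved rigidly by $u_t$ is moved rigidly by $v_t$.
\end{lemma}

\begin{proof}
Nash's decomposition writes $\g_1-u_t^*\euc$ as a finite sum of terms $a^2d\phi^2$. Each $\phi$ is a function on a chart, without critical points and independent of $t$. Each $a$ is supported in that chart, and is a smooth function of the point and of the value of $\g_1-u_t^*\euc$ there. By repeating the terms with smaller coefficients, we may assume that $a|d\phi|$ is small in all the metrics that occur. It suffices to add one term.

For small $\rho$, define a smooth odd function $\alpha(\rho)$ by requiring that the loop
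\[
\gamma(\rho,\vartheta)=\sqrt{1+\rho^2}\,e^{i\alpha(\rho)\sin\vartheta}
\]
have mean $1$. Then $G(\rho,\vartheta)=\int_0^\vartheta(\gamma-1)$ is periodic in $\vartheta$. Using the metric $u_t^*\euc$, let $\mathfrak t=du_t(\nabla\phi)/|\nabla\phi|$, let $\mathfrak n$ be the unit normal, and set
\[
v_t=u_t+\frac{(\Re G)\,\mathfrak t+(\Im G)\,\mathfrak n}{\lambda|\nabla\phi|},\qquad G=G(a|\nabla\phi|,\lambda\phi).
\]
Then $v_t^*\euc=u_t^*\euc+a^2d\phi^2+O(1/\lambda)$. As $\phi$ does not depend on $t$, every $t$-derivative of the remainder is also $O(1/\lambda)$. The formula is local and commutes with rigid motions, which proves the last assertion.

Since $\Re\gamma>0$, for $t\in T_0$ and large $\lambda$ the nearest-point projection of $v_t$ onto $u_t(\M)$ is a local diffeomorphism. It is uniformly close to the identity, so it is a diffeomorphism. Hence $v_t$ is an embedding.
\end{proof}

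{\footnotesize
\begin{thebibliography}{GQRZ26}

\bibitem[AKM24]{AKM24} I.~Alpern, R.~Kupferman and C.~Maor, \emph{Stability of isometric immersions of hypersurfaces}, Forum Math. Sigma \textbf{12} (2024).

\bibitem[Ba\c{s}26]{Bas26} M.~Ba\c{s}tu\u{g}, \emph{Asymptotic rigidity of codimension-1 isometric immersions via quantitative estimates}, arXiv:2604.09387.

\bibitem[CDM24]{CDM24} S.~Conti, G.~Dolzmann and S.~M\"uller, \emph{Optimal rigidity estimates for maps of a compact Riemannian manifold to itself}, arXiv:2402.06448.

\bibitem[Con77]{Con77} R.~Connelly, \emph{A counterexample to the rigidity conjecture for polyhedra}, Publ. Math. IH\'ES \textbf{47} (1977), 333--338.

\bibitem[CV27]{CV27} S.~Cohn-Vossen, \emph{Zwei S\"atze \"uber die Starrheit der Eifl\"achen}, Nachr. Ges. Wiss. G\"ottingen (1927), 125--134.

\bibitem[CV29]{CV29} S.~Cohn-Vossen, \emph{Unstarre geschlossene Fl\"achen}, Math. Ann. \textbf{102} (1929), 10--29.

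\bibitem[GQRZ26]{GQRZ26} M.~Ghomi, H.~Qiu, M.~Raffaelli and Y.~Zhang, \emph{Nonrigidity of smooth tight surfaces}, arXiv:2611.17269.

\bibitem[Gro86]{Gro86} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem[HH06]{HH06} Q.~Han and J.-X.~Hong, \emph{Isometric Embedding of Riemannian Manifolds in Euclidean Spaces}, Amer. Math. Soc., 2006.

\bibitem[K\"al78]{Kal78} A.~K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. \textbf{16} (1978), 29--50.

\bibitem[Kui55]{Kui55} N.~H.~Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. \textbf{17} (1955), 545--556, 683--689.

\bibitem[LN26]{LN26} S.~Li and I.~Newell, \emph{A geometric rigidity estimate for codimension-1 immersions into spheres}, arXiv:2609.37665.

\bibitem[Nas54]{Nas54} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

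\bibitem[Nas56]{Nas56} J.~Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. \textbf{63} (1956), 20--63.

\bibitem[Sab98]{Sab98} I.~Kh.~Sabitov, \emph{The volume as a metric invariant of polyhedra}, Discrete Comput. Geom. \textbf{20} (1998), 405--425.

\bibitem[Sab23]{Sab23} I.~Kh.~Sabitov, \emph{Infinitesimal sliding bendings of compact surfaces and Euler's conjecture}, Sibirsk. Mat. Zh. \textbf{64} (2023), 1065--1082.

\bibitem[Sac62]{Sac62} R.~Sacksteder, \emph{The rigidity of hypersurfaces}, J. Math. Mech. \textbf{11} (1962), 929--939.

\bibitem[See64]{See64} R.~T.~Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. \textbf{15} (1964), 625--626.

\bibitem[Sma58]{Sma58} S.~Smale, \emph{A classification of immersions of the two-sphere}, Trans. Amer. Math. Soc. \textbf{90} (1958), 281--290.

\bibitem[ST02]{ST02} R.~Sa Earp and E.~Toubiana, \emph{Discrete and nondiscrete isometric deformations of surfaces in $\R^3$}, Sibirsk. Mat. Zh. \textbf{43} (2002), no.~4.

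\bibitem[Tay11]{Tay11} M.~E.~Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, second edition, Springer, 2011.

\bibitem[Whi43]{Whi43} H.~Whitney, \emph{Differentiable even functions}, Duke Math. J. \textbf{10} (1943), 159--160.

\end{thebibliography}
}

\end{document}
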